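\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The massive modular Hamiltonian]
{Exact diagonalization of the modular Hamiltonian of a massive free field on an interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The modular Hamiltonian of the free scalar field is known explicitly for half-spaces, and for balls when the mass is zero. For a bounded region and positive mass, most of the available information is numerical. We diagonalize it on an interval, for every mass. The eigenfunctions are obtained from two integral equations on the half-line, whose iteration always converges. We then answer two questions about the block $M$ which acts on initial velocities. For the interval and for the three-dimensional ball, $M$ is not a multiplication operator at any positive mass. For every bounded convex region in every dimension, $M$ converges to $2\pi$ times the distance to the boundary as the mass grows. The method is adapted from the work of Chigansky and Kleptsyna on fractional Brownian motion.
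\end{abstract}

\maketitle

\section{Introduction}

Fix a mass $m>0$ and put $\omega(p)=\sqrt{|p|^2+m^2}$. The one-particle space of the Klein--Gordon field on $\R^n$ is
$$
\cH=L^2\Big(\R^n,\frac{dp}{2(2\pi)^n\omega(p)}\Big).
$$
Cauchy data, consisting of a position $g$ and a velocity $f$, have the positive and negative frequency parts
$$
h_\pm[g,f]=\pm\omega\hat g+i\hat f .
$$
Let $B$ be a bounded open set or a half-space. Its \emph{modular operator} is the positive self-adjoint operator $\Delta$ on $\cH$ associated with the closure of the quadratic form
\begin{equation}\label{form}
\big\|\Delta^{1/2}h_+[g,f]\big\|^2=\big\|h_-[g,f]\big\|^2,\qquad g,f\in C_c^\infty(B;\C).
\end{equation}
The \emph{modular Hamiltonian} is $-\log\Delta=:2\pi L$. Its second quantization generates the vacuum modular group of the observables in $B$, and its quadratic form gives the relative entropy of coherent states \cite{CLR}. Write $h_f=h_+[0,f]$. The block of the modular Hamiltonian acting on velocities is the operator $M$ on $L^2(B)$ defined by
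\begin{equation}\label{defM}
\langle Mf,f'\rangle=4\pi\langle Lh_f,h_{f'}\rangle,\qquad f,f'\in C_c^\infty(B).
\end{equation}

Two cases are classical. If $B=\{\ell>0\}$ is a half-space and $\ell$ is the signed distance to its boundary, then $L$ generates boosts, by the theorem of Bisognano and Wichmann \cite{BW,BGL}. On Schwartz functions,
\begin{equation}\label{BW}
Lh=\omega\,\ell(i\nabla_p)h,\qquad\text{so that}\qquad M=2\pi\ell
\end{equation}
for every mass. If $m=0$ and $B$ is the unit ball in dimension $n\ge2$, conformal symmetry gives $M=\pi(1-|x|^2)$, see \cite{HL,LM}.

A positive mass destroys this symmetry, and finding the modular Hamiltonian of a ball, or even of an interval, has been a standing problem since \cite{HL}. There are general formulas expressing $\Delta$ through functions of truncated convolution operators \cite{FG,BCM}, but they do not diagonalize it. For an interval, the R\'enyi entropies are governed by a Painlev\'e~V equation \cite{CH}. For fermions, the first correction in the mass has been computed \cite{ABCH,CFM}.

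The work closest to ours is the numerical study of Bostelmann, Cadamuro and Minz \cite{BCM} for $n=1$ and $n=3$, where $M$ is denoted by $M_-$. It indicates that $M$ depends on the mass and is at least close to a multiplication operator. For large mass the computed profile approaches $2\pi(1-|x|)$. The same triangular profile had been seen in lattice models \cite{EDTP}. We know of no earlier proof of this limit, and of no earlier decision whether $M$ is exactly a multiplication operator.

This paper contains three results:
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item the spectral resolution of $L$ for an interval and every $m>0$, with normalized eigenfunctions given by a convergent series of explicit integrals;
\item a proof that $M$ for an interval is never a multiplication operator;
\item the large mass limit of $M$ for all bounded convex regions in all dimensions.
\end{enumerate}
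They are applied to the three-dimensional ball and to the entropy of wave packets.

The main idea is taken from Chigansky and Kleptsyna \cite{CK}, who developed it from Ukai's paper \cite{Ukai} to study fractional Brownian covariance operators. The Laplace transform of a solution on an interval is holomorphic a priori, while the equation represents it by an expression with apparent singularities. Their removal is a Riemann boundary value problem, equivalent to contractive integral equations on a half-line. Here the problem is posed on the complexified mass shell. The spectrum is continuous, so the algebraic equation for the eigenvalues in \cite{CK} is replaced by a computation of the spectral measure.

Two further connections deserve credit. Modular eigenfunctions of massless fields were found from boundary value problems in the Euclidean plane in \cite{ACHP}. Kernels of the type \eqref{A} below are familiar from the theory of massive fields with monodromy and of Painlev\'e equations \cite{SMJ,TW}.

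\subsection{Notation and standard facts}
We use $\hat f(p)=\int f(x)e^{-ip\cdot x}dx$, and scalar products are linear in the first argument. Powers take their principal values. We write $F^*(z)=\overline{F(\bar z)}$ and $r(z)=|z|+|z|^{-1}$, and $K_\nu$ is the Macdonald function. The space $C[0,\infty]$ consists of continuous functions with a finite limit at infinity.

Let $\cR_B$ be the closure of the set of vectors $h_+[g,f]$ with real $g,f\in C_c^\infty(B)$. We use the following facts from modular theory, see \cite{BGL,FG}. The sum $\cR_B+i\cR_B$ is direct and dense, and it is the domain of $\Delta^{1/2}$. There is an antiunitary involution $J$ such that
\begin{equation}\label{tomita}
J\Delta J=\Delta^{-1},\qquad \Delta^{1/2}h=Jh\quad(h\in\cR_B),\qquad \Delta^{it}\cR_B=\cR_B\quad(t\in\R).
\end{equation}
Every unitary or antiunitary operator which maps $\cR_B$ onto itself commutes with $\Delta$.

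\section{The main results}

\subsection{The interval}
By scaling it suffices to take $B=(-1,1)$. Parametrize the mass shell by
$$
p(z)=\frac m2\Big(z-\frac1z\Big),\qquad E(z)=\frac m2\Big(z+\frac1z\Big).
$$
The substitution $p=p(z)$, $z>0$, identifies $\cH$ with $L^2\big((0,\infty),\frac{dz}{4\pi z}\big)$. The reflection $x\mapsto-x$ becomes $z\mapsto1/z$. For $s\in\C$ define
\begin{equation}\label{A}
(A_sy)(\tau)=\frac{\sinh\pi s}{\pi i}\int_0^\infty
\frac{t^{-2is}e^{-m(t+1/t)}}{t+\tau}\,y(t)\,dt,
\end{equation}
and consider the system
\begin{equation}\label{sys}
u=1+A_sv,\qquad v=A_{-s}u .
\end{equation}
The right hand sides extend $u$ and $v$ holomorphically to $\C\setminus(-\infty,0]$. For $\sigma=\pm1$ put
\begin{align}
y_s^\sigma(t)&=\frac{u(t)+\sigma v(1/t)}{u(0)},\label{y}\\
\psi_s^\sigma(z)&=z^{is}e^{-ip(z)}y_s^\sigma(iz)+\sigma z^{-is}e^{ip(z)}y_s^\sigma(i/z),\qquad z>0.\label{psi}
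\end{align}
The corresponding functions of the position $x\in(-1,1)$ are
\begin{equation}\label{chi}
\begin{pmatrix}\chi_s^\sigma(x)\\ \eta_s^\sigma(x)\end{pmatrix}
=\int_\R\begin{pmatrix}1\\ m\sinh\theta\end{pmatrix}e^{is\theta}y_s^\sigma(e^\theta)
\Big(e^{-m(1-x)\cosh\theta}+\sigma e^{-m(1+x)\cosh\theta}\Big)d\theta .
\end{equation}

\begin{thm}\label{T1}
Let $B=(-1,1)$ and $m>0$.

\medskip\noindent
{\bf 1.} For each real $s$ the system \eqref{sys} has a unique solution in $C[0,\infty]^2$. It satisfies $|u(0)|\ge1$ and
\begin{equation}\label{series}
u=\sum_{k=0}^\infty(A_sA_{-s})^k1,\qquad
\big\|(A_sA_{-s})^k1\big\|_\infty\le C_{m,s}\tanh^{2k}(\pi s).
\end{equation}

\medskip\noindent
{\bf 2.} The map $h\mapsto\big(\langle h,\psi_s^+\rangle,\langle h,\psi_s^-\rangle\big)$, defined for $h\in C_c^\infty(0,\infty)$, extends to a unitary operator from $\cH$ onto $L^2(\R,ds)\oplus L^2(\R,ds)$. It transforms $L$ into multiplication by $s$.

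\medskip\noindent
{\bf 3.} If $h=h_+[g,f]$ with real $g,f\in C_c^\infty(-1,1)$, then
\begin{equation}\label{quad}
\langle-\log\Delta\,h,h\rangle=\frac1{4\pi}\sum_{\sigma=\pm1}\int_0^\infty s\sinh(\pi s)
\bigg|\int_{-1}^1\big(f\chi_s^\sigma+g\eta_s^\sigma\big)dx\bigg|^2ds .
\end{equation}
For $g=0$ the left hand side equals $\frac12\langle Mf,f\rangle$.

\medskip\noindent
{\bf 4.} Let $\sigma=\pm1$ and let $I\subset(0,1)$ be a nonempty open interval. There is no function $w$ such that $Mf=wf$ for all $f\in C_c^\infty(I\cup-I)$ with $f(-x)=\sigma f(x)$. In particular, $M$ is not a multiplication operator.
\end{thm}

\begin{rem}\
\medskip

\noindent a) Keeping only the first term in the iteration of \eqref{sys} gives $y_s^\sigma=1$ and
$$
\chi_s^\sigma(x)=2K_{is}\big(m(1-x)\big)+2\sigma K_{is}\big(m(1+x)\big).
$$
These are the boost eigenfunctions of the half-lines $x<1$ and $x>-1$. Thus \eqref{quad} is a version of the Kontorovich--Lebedev expansion for an interval. Each application of $A_{\pm s}$ accounts for one passage between the endpoints.

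\medskip
\noindent b) The answer is a series and not a closed formula in classical functions. Its convergence requires no assumption on $m$ or $s$, although the coefficient $\sinh\pi s$ in \eqref{A} is unbounded.

\medskip
\noindent c) Part 4 also excludes operators of the form $f(x)\mapsto w_1(x)f(x)+w_2(x)f(-x)$.
\end{rem}

\subsection{Large mass}
Operator monotonicity and \eqref{BW} give the known upper bound $M\le2\pi\ell$ for each half-space $\{\ell>0\}$ containing $B$. The next theorem shows that, in the limit, the nearest half-space gives the exact answer at every point.

\begin{thm}\label{T2}\
\medskip

\noindent
{\bf 1.} Let $B=(-1,1)$. For each $\eps\in(0,1)$ there are $c,C>0$ such that
$$
\sup_{z\in\R}\big|y_s^\sigma(iz)-1\big|\le Ce^{-cm}
\qquad\text{whenever } m\ge C,\quad 0\le s\le(1-\eps)m .
$$

\medskip\noindent
{\bf 2.} Let $n\ge1$ and let $B\subset\R^n$ be a bounded convex open set. Then for every $f\in L^2(B)$,
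$$
\lim_{m\to\infty}\big\|Mf-2\pi\operatorname{dist}(\cdot,\partial B)f\big\|_{L^2(B)}=0 .
$$
\end{thm}

\begin{rem}\
\medskip

\noindent a) For the unit ball the limit is $2\pi(1-|x|)$. Hence in every dimension $M$ differs from $\pi(1-|x|^2)$ for all large $m$.

\medskip
\noindent b) Two questions are not settled here. In dimensions $n\ge2$ we diagonalize $L$ only in the radial sector for $n=3$. We also do not study high frequencies at fixed mass, where the massless generator is expected to give the leading term \cite{SW,ABCH}.
\end{rem}

\section{Some applications}

\subsection{The double cone in four-dimensional spacetime}
The case of main physical interest is the ball in $\R^3$, whose causal completion is a double cone.

\begin{prop}\label{P1}
Let $B$ be the unit ball in $\R^3$ and $m>0$. On radial vectors, $L$ is unitarily equivalent to the part $\sigma=-1$ of the operator in Theorem \ref{T1}. The equivalence sends odd data $f$ on the line to $f(|x|)/(\sqrt{2\pi}\,|x|)$. The operator $M$ is not a multiplication operator, and it is not independent of $m\in(0,\infty)$.
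\end{prop}

\subsection{Entropy of wave packets}
The wave with real data $(0,f)$, $f\in C_c^\infty(B)$, has energy $\mathcal E(f)=\frac12\|f\|^2$. Its entropy in $B$, in the sense of \cite{CLR}, is $\mathcal S(f)=\frac12\langle Mf,f\rangle$. In a ball of radius $R$, comparison with half-spaces gives the Bekenstein-type inequality $\mathcal S\le2\pi R\,\mathcal E$. For massless waves of this form the best constant is only $\pi R$. Massive waves attain the full constant in the limit.

\begin{prop}\label{P2}
For a ball of radius $R$ in any dimension,
$$
\lim_{m\to\infty}\ \sup_{f\ne0}\frac{\mathcal S(f)}{\mathcal E(f)}=2\pi R .
$$
\end{prop}

\section{The proof outline}

The first three steps are modeled on \cite{CK}. The others are specific to the modular problem.

\medskip\noindent
{\em 1) The Laplace transform.} For data on an interval, $h_+$ and $h_-$ are the restrictions of one function $F$, holomorphic in $\C\setminus\{0\}$, to the two real half-lines. The equation $(1-e^{2\pi s}\Delta)F=h$ becomes a relation on the real line with a piecewise constant coefficient.

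\medskip\noindent
{\em 2) Removal of singularities.} This coefficient is factorized by two branches of $z^{is}$. The result is an expression for $F$ through two auxiliary functions, with an apparent discontinuity along the imaginary axis. Requiring continuity gives a Riemann boundary value problem.

\medskip\noindent
{\em 3) The integral equations.} The Sokhotski--Plemelj formula turns this problem into \eqref{sys}. In a Hardy space norm, $A_s$ is a contraction with constant $\tanh\pi|s|$.

\medskip\noindent
{\em 4) The spectral measure.} Square integrability of $F$ imposes one linear condition, which is different for $\Im s>0$ and $\Im s<0$. A Green's identity evaluates the resulting jump of the resolvent.

\medskip\noindent
{\em 5) Continuation in the spectral parameter.} If $M$ were local, the ratio $s\chi_s^\sigma/\eta_s^\sigma$ would not depend on $s$. It is meromorphic in $s$, and it is explicit at $s=i$ and $s=2i$, where $A_{\pm s}=0$. The two values differ.

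\medskip\noindent
{\em 6) Asymptotic analysis.} For $s\le(1-\eps)m$ a rotation of the contour makes the kernel exponentially small. The even eigenfunction, viewed as a function of energy, then serves as a filter in any dimension. It suppresses negative frequencies at the optimal rate and enlarges supports by a controlled amount.

\section{Proof of Theorem \ref{T1}}

\subsection{Comparison with half-spaces}
We first record some standard consequences of monotonicity. They also show that \eqref{defM} defines a bounded operator.

\begin{lem}\label{Lcomp}
Let $B\subset\R^n$ be bounded and open, and let $W=\{\ell>0\}\supset B$ be a half-space. Let $h=h_+[g,f]$ with real $g,f\in C_c^\infty(B)$. Denote by $\mu_B,\mu_W$ the spectral measures of $L_B,L_W$ for the vector $h$. Then, for $0<a'<a$,
\begin{gather}
\mu_B\big((a,\infty)\big)\le2\mu_W\big((a',\infty)\big)+2e^{-2\pi(a-a')}\|h\|^2,\label{tail}\\
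d\mu_B(-s)=e^{-2\pi s}d\mu_B(s).\label{kms}
\end{gather}
The vector $h$ belongs to the domain of every power of $L_B$. The operator $M$ is real and $0\le M\le2\pi\ell$.
\end{lem}

\begin{proof}
The form \eqref{form} for $W$ extends the form for $B$. Therefore
\begin{equation}\label{mono}
(\Delta_B+t)^{-1}\le(\Delta_W+t)^{-1},\qquad t>0.
\end{equation}
For $t=e^{-2\pi a}$ we have $t(\Delta+t)^{-1}=(1+e^{2\pi(a-L)})^{-1}$, and \eqref{tail} follows. The first two relations in \eqref{tomita} give \eqref{kms}. By \eqref{BW}, $\mu_W$ has all moments. Taking $a'=a/2$ in \eqref{tail} and using \eqref{kms}, we see that $\mu_B$ has all moments too.

The antiunitary map $\Theta h(p)=\overline{h(-p)}$ sends $h_+[g,f]$ to $h_+[g,-f]$ for real data. It therefore commutes with $L_B$, and \eqref{defM} is real for real $f,f'$. By \eqref{kms},
\begin{equation}\label{mean}
\langle L_Bh,h\rangle=\int_0^\infty s(1-e^{-2\pi s})\,d\mu_B(s)\ge0 .
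\end{equation}
Finally, \eqref{mono} and the identity $-\log\lambda=\int_0^\infty\big((\lambda+t)^{-1}-(1+t)^{-1}\big)dt$ give $\langle L_Bh,h\rangle\le\langle L_Wh,h\rangle$.
\end{proof}

In the rest of this section $B=(-1,1)$.

\subsection{The Laplace transform}
To data $(g,f)$ supported in $[-1,1]$ associate the function
\begin{equation}\label{LT}
F(z)=\int\big(E(z)g(x)+if(x)\big)e^{-ip(z)x}dx,\qquad z\in\C\setminus\{0\}.
\end{equation}
Each real half-line is mapped by $p$ onto $\R$, with $dp/\omega=dz/|z|$, and $E=\pm\omega$ for $\pm z>0$. Thus $F$ represents $h_+$ for $z>0$ and $h_-$ for $z<0$. We identify $F$ with its restriction to $z>0$ when treating it as a vector of $\cH$. Note that $\Im p(z)$ has the sign of $\Im z$. Put
$$
\Lambda(z)=1\quad(z>0),\qquad \Lambda(z)=e^{2\pi s}\quad(z<0).
$$

\begin{lem}\label{Lres}
Let $0<|\Im s|<1/2$ and $h\in C_c^\infty(0,\infty)$. Let $F$ be holomorphic in $\C\setminus\{0\}$, with $|F|\le Cr^Ne^{|\Im p|}$ for some $N$, and $F\in L^2(\R,dz/|z|)$. Suppose that
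\begin{equation}\label{WH}
\Lambda F=h+e^{ip}\Phi_++e^{-ip}\Phi_-\qquad\text{on }\R\setminus\{0\},
\end{equation}
where $\Phi_\pm$ are holomorphic for $\pm\Im z>0$, continuous up to $\R\setminus\{0\}$, and bounded by $Cr^N$. Then $F=(1-e^{2\pi s}\Delta)^{-1}h$.
\end{lem}

\begin{proof}
The map $z\mapsto-1/z$ preserves $p$ and changes the sign of $E$. Hence
$$
\hat g=\frac{F(z)-F(-1/z)}{2E(z)},\qquad i\hat f=\frac{F(z)+F(-1/z)}2
$$
are entire functions of $p$; the first numerator vanishes at the zeros $\pm i$ of $E$. By the Paley--Wiener--Schwartz theorem, $g$ and $f$ are distributions supported in $[-1,1]$. The integrability of $|F|^2$ means that $g\in H^{1/2}(\R)$ and $f\in H^{-1/2}(\R)$. Dilating slightly and mollifying, we approximate them in these norms by elements of $C_c^\infty(-1,1)$. So $F$ belongs to the domain of the closed form \eqref{form}.

Let $G$ be the transform \eqref{LT} of data in $C_c^\infty(-1,1)$. Since $1/z$ is negative for $z<0$,
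$$
\langle F,G\rangle-e^{2\pi s}\langle\Delta^{1/2}F,\Delta^{1/2}G\rangle
=\frac1{4\pi}\int_\R\Lambda F\,G^*\,\frac{dz}z .
$$
We have $|G^*|\le C_kr^{-k}e^{|\Im p|}$ for every $k$. By Cauchy's theorem in the two half-planes, the terms $e^{\pm ip}\Phi_\pm$ in \eqref{WH} contribute nothing to the integral. It therefore equals $\langle h,G\rangle$. Such $G$ form a core of the form, and $e^{-2\pi s}\notin[0,\infty)$, so the claim follows.
\end{proof}

\subsection{Removal of singularities}
The coefficient $\Lambda$ is the ratio of the boundary values of $z^{is}$ from below and from above. Accordingly we put $\Phi_-=z^{is}U$ and $\Phi_+=z^{-is}V$. Continuing \eqref{WH} from the two real half-lines leads to the expression
\begin{equation}\label{F}
F(z)=\begin{cases}
z^{is}e^{-ip}U(z)+z^{-is}e^{ip}V(z),&\Re z>0,\\[2pt]
e^{-\pi s}\big((-z)^{is}e^{-ip}U(z)+(-z)^{-is}e^{ip}V(z)\big),&\Re z<0 .
\end{cases}
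\end{equation}

Let $s\in\C$ and $h\in C_c^\infty(0,\infty)$. We call $(U,V)$ a \emph{solution with source $h$} if the following three conditions hold.

First, $U$ is holomorphic off $i[0,\infty)\cup\operatorname{supp}h$, and $V$ is holomorphic off $-i[0,\infty)\cup\operatorname{supp}h$. Both are bounded and have continuous one-sided limits on the cuts.

Second, $U(z)=U(0)+O(|z|)$ at the origin and $U(z)=U(\infty)+O(|z|^{-1})$ at infinity, and similarly for $V$.

Third, for $t>0$,
\begin{equation}\label{jump1}
\begin{aligned}
U(it-0)-U(it+0)&=2\sinh(\pi s)\,t^{-2is}e^{-m(t+1/t)}V(it),\\
V(-it-0)-V(-it+0)&=2\sinh(\pi s)\,t^{2is}e^{-m(t+1/t)}U(-it),
\end{aligned}
\end{equation}
and
\begin{equation}\label{jump2}
\begin{aligned}
U(t+i0)-U(t-i0)&=t^{-is}e^{ip(t)}h(t),\\
V(t+i0)-V(t-i0)&=-t^{is}e^{-ip(t)}h(t).
\end{aligned}
\end{equation}

\begin{lem}\label{Lrem}
If $(U,V)$ is a solution with source $h$, then \eqref{F} extends holomorphically to $\C\setminus\{0\}$. It satisfies $|F|\le Cr^{|\Im s|}e^{|\Im p|}$ and \eqref{WH}. Moreover, $\big(V(1/z),U(1/z)\big)$ is a solution with source $h(1/z)$, and the corresponding function is $F(1/z)$.
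\end{lem}

\begin{proof}
At $z=it$ the limits of \eqref{F} from the right and from the left are
\begin{align*}
F(it+0)&=e^{-\pi s/2}t^{is}e^{-ip}U(it+0)+e^{\pi s/2}t^{-is}e^{ip}V(it),\\
F(it-0)&=e^{-\pi s/2}t^{is}e^{-ip}U(it-0)+e^{-3\pi s/2}t^{-is}e^{ip}V(it).
\end{align*}
Since $e^{2ip(it)}=e^{-m(t+1/t)}$, they coincide exactly when the first condition in \eqref{jump1} holds. In the same way, the second condition is equivalent to continuity at $-it$. The two jumps \eqref{jump2} cancel in $F$. By Morera's theorem $F$ is holomorphic, and the bound is clear from \eqref{F}.

For $z>0$, relation \eqref{WH} follows from \eqref{jump2}. For $z<0$ it follows from $\Phi_-=e^{\pi s}|z|^{is}U$ and $\Phi_+=e^{\pi s}|z|^{-is}V$. The last assertion is checked by substitution, using $p(1/z)=-p(z)$.
\end{proof}

\subsection{The integral equations}
Let $U_h$ and $V_h$ be the Cauchy integrals $\frac1{2\pi i}\int_0^\infty\frac{\phi(t)}{t-z}dt$ of the two right hand sides $\phi$ in \eqref{jump2}. Let $c\in\C$, and suppose that $u,v\in C[0,\infty]$ satisfy
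\begin{equation}\label{sysh}
u(t)=c+U_h(-it)+(A_sv)(t),\qquad v(t)=V_h(it)+(A_{-s}u)(t).
\end{equation}
Define
\begin{equation}\label{UV}
U(z)=c+U_h(z)+(A_sv)(iz),\qquad V(z)=V_h(z)+(A_{-s}u)(-iz).
\end{equation}
Then $U(-it)=u(t)$ and $V(it)=v(t)$.

By \eqref{sysh}, $u$ and $v$ are smooth with bounded derivatives. The densities of the Cauchy integrals in \eqref{UV} are therefore smooth, and they vanish to infinite order at $0$ and $\infty$. Such integrals are continuously differentiable up to the cuts, also at $0$ and $\infty$ on the Riemann sphere. The Sokhotski--Plemelj formula \cite{Gakhov} gives \eqref{jump1} and \eqref{jump2}. Hence \eqref{UV} is a solution with source $h$, and $U(\infty)=c$, $V(\infty)=0$. The system \eqref{sys} is the case $c=1$, $h=0$.

\begin{lem}\label{Lsolve}
For real $s$ the system \eqref{sysh} is uniquely solvable in $C[0,\infty]^2$, and \eqref{series} holds. The solution is meromorphic in $s\in\C$ and has no poles on $\R\cup i\mathbb Z$.
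\end{lem}

\begin{proof}
Let $\mathcal Y$ be the class of functions which are holomorphic in $\Re t>0$, continuous in $\Re t\ge0$, and $O(|t|^{-1})$ at infinity. Equip it with the Hardy norm $\|y\|_*^2=\int_\R|y(i\zeta)|^2d\zeta$. The operator $A_s$ maps $C[0,\infty]$ into $\mathcal Y$. We claim that
\begin{equation}\label{contr}
\|A_sy\|_*\le\tanh(\pi|s|)\,\|y\|_*,\qquad y\in\mathcal Y,\quad s\in\R .
\end{equation}

Put $Y(\zeta)=y(-i\zeta)$ and $b(\zeta)=|\zeta|^{-2is}e^{2ip(\zeta)}$. For $\Im z<0$,
\begin{equation}\label{hankel}
(A_sy)(iz)=\frac1{2\pi i}\int_\R\frac{b(\zeta)Y(\zeta)}{\zeta-z}\,d\zeta .
\end{equation}
Indeed, rotate both real half-lines to the ray $\zeta=it$. The factor $|\zeta|^{-2is}$ continues from them to $e^{\pi s}t^{-2is}$ and $e^{-\pi s}t^{-2is}$, and the two rays have opposite orientations. This produces \eqref{A}.

The function
$$
b_0(\zeta)=\frac{2}{1+e^{2\pi s}}\,\zeta^{-2is}e^{2ip(\zeta)}
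$$
is bounded and holomorphic in the upper half-plane. So $b$ can be replaced by $b-b_0$ in \eqref{hankel}. On both real half-lines $|b-b_0|=\tanh\pi|s|$. The Cauchy projection has norm one in $L^2(\R)$, and \eqref{contr} follows.

Cauchy's formula gives $|y(t)|\le t^{-1/2}\|y\|_*$ for $t>0$, whence $\|A_sy\|_\infty\le C_{m,s}\|y\|_*$. Together with \eqref{contr} this proves the bound in \eqref{series}, and the series solves \eqref{sys}. A solution of $u=A_sv$, $v=A_{-s}u$ belongs to $\mathcal Y^2$, so it vanishes by \eqref{contr}.

The operators $A_{\pm s}$ are compact on $C[0,\infty]$ and entire in $s$, because of the factor $e^{-m(t+1/t)}$. They vanish for $s\in i\mathbb Z$. The free terms in \eqref{sysh} are also entire in $s$. The remaining assertions follow from the Fredholm alternative and the analytic Fredholm theorem.
\end{proof}

\subsection{Green's identity}
For a function $Q$ with limits at $0$ and $\infty$, write $[Q]=Q(0)-Q(\infty)$.

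\begin{lem}\label{Lgreen}
Let $s$ be real. Let $(U,V)$ be a solution with source $h$, and let $(U_1,V_1)$ be a solution with source $0$. Denote the corresponding functions \eqref{F} by $F$ and $F_1$. Then
\begin{equation}\label{green}
\int_0^\infty h\,\overline{F_1}\,\frac{dz}z=2\pi i\,\big[U\overline{U_1}-V\overline{V_1}\big].
\end{equation}
\end{lem}

\begin{proof}
The function $e^{ip}\Phi_+F_1^*$ is holomorphic in the upper half-plane. By \eqref{F}, in both upper quadrants it equals $VV_1^*+O(|e^{2ip}|)$. Integrate it against $dz/z$ around the upper half of the annulus $1/T<|z|<T$. On the two arcs, $e^{2ip}$ is bounded and tends to zero at every interior angle as $T\to\infty$. Hence
$$
\int_\R e^{ip}\Phi_+\overline{F_1}\,\frac{dz}z=\pi i\,[V\overline{V_1}],
$$
where the integral is the limit of those over $1/T<|z|<T$. The lower half-plane similarly gives $-\pi i[U\overline{U_1}]$ for the term $e^{-ip}\Phi_-$.

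Let $Q$ denote the bracket in \eqref{green}. By \eqref{WH} we have shown that
$$
\int_\R(\Lambda F-h)\overline{F_1}\,\frac{dz}z=-\pi iQ .
$$
Exchange the two solutions and take complex conjugates. Since $\Lambda$ is real, this gives $\int_\R\Lambda F\overline{F_1}\,dz/z=\pi iQ$. Subtraction yields \eqref{green}.
\end{proof}

Apply the lemma with $h=0$, taking both solutions equal to the one obtained from \eqref{sys}. The result is $|u(0)|^2-|v(0)|^2=1$. Together with Lemma \ref{Lsolve}, this proves part 1 of the theorem.

We say that a solution has \emph{parity} $\sigma$ if $V(z)=\sigma U(1/z)$. Put $\Psi(z)=y_s^\sigma(iz)$. By \eqref{y} and Lemma \ref{Lrem}, the pair $\big(\Psi(z),\sigma\Psi(1/z)\big)$ is a solution of parity $\sigma$ with source $0$. It satisfies $\Psi(0)=1$, and its function \eqref{F} is the holomorphic extension of $\psi_s^\sigma$. For any solution of parity $\sigma$ with source $h$, formula \eqref{green} now reads
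\begin{equation}\label{green2}
\langle h,\psi_s^\sigma\rangle=i\,\big(U(0)-U(\infty)\overline{\Psi(\infty)}\big).
\end{equation}
The choice $U=\Psi$, $h=0$ shows that $|\Psi(\infty)|=1$ for real $s$.

\subsection{The spectral measure}
Let $h\in C_c^\infty(0,\infty)$ satisfy $h(1/z)=\sigma h(z)$. Solve \eqref{sysh} with $c=0$ and symmetrize by means of Lemma \ref{Lrem}. This gives a solution of parity $\sigma$ with source $h$, which is holomorphic in $s$ near the real axis. From its first component $U$ form two more such solutions:
$$
U_>=U-U(0)\Psi,\qquad U_<=U-\frac{U(\infty)}{\Psi(\infty)}\Psi .
$$
They are also holomorphic in $s$ near the real axis, and $U_>(0)=U_<(\infty)=0$. Let $F_>$ and $F_<$ be the corresponding functions \eqref{F}.

Suppose $\Im s>0$ is small. We have $U_>(0)=V_>(\infty)=0$, so \eqref{F} gives $F_>=O(r^{-\Im s})$ on the real line. By Lemmas \ref{Lres} and \ref{Lrem},
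$$
F_>=(1-e^{2\pi s}\Delta)^{-1}h .
$$
For small $\Im s<0$ the same holds with $F_<$ in place of $F_>$. For real $s$, formula \eqref{green2} gives $\langle h,\psi_s^\sigma\rangle=iU_<(0)$. Since $U_>-U_<$ is a multiple of $\Psi$,
\begin{equation}\label{stone}
F_>-F_<=-U_<(0)\,\psi_s^\sigma=i\langle h,\psi_s^\sigma\rangle\,\psi_s^\sigma .
\end{equation}

Let $\mu$ be the spectral measure of $L$ for $h$. Then
$$
\big\langle(1-e^{2\pi s}\Delta)^{-1}h,h\big\rangle
=\int_\R\frac{d\mu(\lambda)}{1-e^{2\pi(s-\lambda)}}
=\frac1{2\pi}\int_\R\frac{d\mu(\lambda)}{\lambda-s}+Z(s),
$$
where $Z$ is holomorphic in $|\Im s|<1/2$. We have shown that the left hand side extends continuously to the real axis from either side. By the Stieltjes inversion formula and \eqref{stone}, $\mu$ is absolutely continuous and
$$
d\mu(s)=|\langle h,\psi_s^\sigma\rangle|^2ds .
$$

The reflection commutes with $L$, and $\langle h,\psi_s^{-\sigma}\rangle=0$. By polarization, the map in part 2 extends to an isometry which intertwines bounded Borel functions of $L$ with the same functions of $s$.

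In each parity its range is a closed subspace invariant under these multiplications. So it equals $L^2(\Omega)$ for a Borel set $\Omega\subset\R$. By \eqref{psi} and $\Psi(0)=1$, the function $\psi_s^\sigma$ is not identically zero. Therefore near each real point some transform $\langle h,\psi_s^\sigma\rangle$ is continuous and does not vanish. Thus $\Omega$ has full measure, and part 2 is proved.

\subsection{Return to position space}
The functions $\psi_s^\sigma$ are bounded on $(0,\infty)$, locally uniformly in $s$. The transform of any $h\in\cH\cap L^1(dz/z)$ is therefore given by the same integral.

Let $G=h_+[g,f]$ with real $g,f\in C_c^\infty(-1,1)$, so that
$$
G^*(z)=\int\big(E(z)g(x)-if(x)\big)e^{ip(z)x}dx .
$$
In $\int_0^\infty\psi_s^\sigma G^*dz/z$, rotate the contribution of the first term of \eqref{psi} to the ray $z=-ie^\theta$. On this ray
$$
z^{is}=e^{\pi s/2}e^{is\theta},\qquad E=-im\sinh\theta,\qquad e^{-ip(1-x)}=e^{-m(1-x)\cosh\theta}.
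$$
The second term is reduced to the first by $z\mapsto1/z$, $x\mapsto-x$. We obtain
\begin{equation}\label{pair}
\big\langle\psi_s^\sigma,h_+[g,f]\big\rangle
=\frac{e^{\pi s/2}}{4\pi i}\int_{-1}^1\big(f\chi_s^\sigma+g\eta_s^\sigma\big)dx .
\end{equation}
Part 3 follows from part 2, \eqref{mean} and \eqref{pair}. By mollification, \eqref{pair} also describes the transform, for almost all $s$, when $g\in H^{1/2}(\R)$ is real and has compact support in $(-1,1)$.

\subsection{Continuation in the spectral parameter}
Let $f\in C_c^\infty(-1,1)$ be real. By Lemma \ref{Lcomp}, $h_f$ is in the domain of $L$. Differentiating $\Delta^{-it}h_f\in\cR_B$ at $t=0$ shows that $2\pi iLh_f\in\cR_B$. This vector is fixed by $\Theta$, so it equals $h_+[g,0]$ for a real $g\in H^{1/2}(\R)$ supported in $[-1,1]$. For real $f'\in C_c^\infty(-1,1)$,
$$
\big\langle h_+[g,0],h_{f'}\big\rangle=-\frac i2\int gf'dx .
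$$
Comparison with \eqref{defM} gives $g=-Mf$, that is,
\begin{equation}\label{LM}
2\pi Lh_f=i\,h_+[Mf,0].
\end{equation}

Assume that a function $w$ as in part 4 exists. It is real, even and locally square integrable on $I\cup-I$. For the functions $f$ in question, $Mf=wf$ has compact support in $(-1,1)$. Apply the spectral transform to \eqref{LM} and use \eqref{pair}:
$$
2\pi s\int f\chi_s^\sigma\,dx=-i\int wf\eta_s^\sigma\,dx .
$$
Both sides are continuous in $s$, so this holds for every real $s$. The functions $\chi_s^\sigma$ and $\eta_s^\sigma$ have parity $\sigma$. Hence $2\pi s\chi_s^\sigma=-iw\eta_s^\sigma$ almost everywhere on $I$. Eliminating $w$, we find
\begin{equation}\label{cross}
s\,\chi_s^\sigma(x)\,\eta_{s'}^\sigma(x)=s'\,\chi_{s'}^\sigma(x)\,\eta_s^\sigma(x),\qquad x\in I,\quad s,s'\in\R .
\end{equation}

By Lemma \ref{Lsolve} and \eqref{chi}, both sides are meromorphic in each of $s,s'\in\C$. At $s=ik$, $k=1,2$, the system \eqref{sys} gives $u=1$ and $v=0$, so that $y_s^\sigma=1$. Put
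$$
\alpha_k=2K_k\big(m(1-x)\big),\qquad \beta_k=2K_k\big(m(1+x)\big).
$$
Then \eqref{chi}, with an integration by parts for $\eta$, gives
$$
\chi_s^\sigma=\alpha_k+\sigma\beta_k,\qquad
\eta_s^\sigma=is\Big(\frac{\alpha_k}{1-x}+\frac{\sigma\beta_k}{1+x}\Big),\qquad s=ik .
$$
Thus \eqref{cross}, continued to $s=i$ and $s'=2i$, becomes
$$
\Big(\frac1{1+x}-\frac1{1-x}\Big)(\alpha_1\beta_2-\alpha_2\beta_1)=0,\qquad x\in I .
$$
By analyticity, $\alpha_2/\alpha_1=\beta_2/\beta_1$ for all $x\in(0,1)$. As $x\to1$, the left hand side tends to infinity and the right hand side stays bounded. This contradiction proves part 4. \qed

\section{Proof of Theorem \ref{T2}}

\subsection{Asymptotic analysis of the integral equations}
Let $(U,V)$ be the solution \eqref{UV} with $c=1$ and $h=0$. For $\Im z\le0$, formula \eqref{A} can be written as
$$
U(z)-1=\frac{1-e^{-2\pi s}}{2\pi i}\int_0^{i\infty}\frac{\zeta^{-2is}e^{2ip(\zeta)}V(\zeta)}{\zeta-z}\,d\zeta .
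$$
Choose $\gamma\in(0,\pi/2)$ with $\sin\gamma>(1-\eps)\gamma$, and rotate the contour to $\zeta=te^{i\gamma}$. There
$$
|\zeta-z|\ge t\sin\gamma,\qquad
\big|\zeta^{-2is}e^{2ip(\zeta)}\big|=e^{2s\gamma-m(t+1/t)\sin\gamma}.
$$
For $0\le s\le(1-\eps)m$ and $m\ge1$ it follows that
$$
\sup_{\Im z\le0}|U-1|\le\delta\sup_{\Im z\ge0}|V|,\qquad
\delta=\frac{e^{2s\gamma}K_0(2m\sin\gamma)}{\pi\sin\gamma}\le Ce^{-cm}.
$$
The ray $\zeta=te^{-i\gamma}$ gives in the same way $\sup_{\Im z\ge0}|V|\le\delta\sup_{\Im z\le0}|U|$. All these suprema are finite. For large $m$ we conclude that $U=1+O(\delta)$ and $V=O(\delta)$ on the real line. Since $y_s^\sigma(iz)=(U(z)+\sigma V(1/z))/U(0)$, part 1 follows.

\subsection{The eigenfunction as an energy filter}

\begin{lem}\label{Lfilter}
Fix $d>0$ and $\eps\in(0,1)$. For all large $m$ there is an entire function $\Gamma$ such that $|\Gamma(E)|\le C_me^{d|\Im E|}$ and, for $p\in\R^n$,
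$$
|\Gamma(\omega)|\le3,\qquad
|\Gamma(-\omega)|\le3e^{-\pi(1-\eps)md},\qquad
\lim_{m\to\infty}\Gamma(\omega(p))=2\cos(\eps d|p|).
$$
\end{lem}

\begin{proof}
Take the eigenfunction $\psi_s^+$ of the interval for the mass $md$, with $s=(1-\eps)md$. Its extension \eqref{F} is holomorphic in $\C\setminus\{0\}$ and invariant under $z\mapsto1/z$. It is therefore an entire function $\Gamma$ of $E=\frac m2(z+1/z)$.

The exponentials in \eqref{F} are now $e^{\pm id\,p(z)}$, where $p(z)=\frac m2(z-1/z)$. One of the numbers $p(z)\pm E(z)$ has modulus at most $m$. Hence $|\Im p(z)|\le|\Im E|+m$, which gives the growth bound.

The point $E=\omega(p)$ corresponds to $z=e^\theta$ with $m\sinh\theta=|p|$. By part 1,
$$
\Gamma(\omega)=2\cos(s\theta-d|p|)+O(e^{-cm}),
$$
and $s\theta\to(1-\eps)d|p|$. The point $E=-\omega$ corresponds to $z<0$. There the second line of \eqref{F} and part 1 give $|\Gamma|\le3e^{-\pi s}$.
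\end{proof}

\subsection{Convergence of the spectral projections}
Let $B\subset\R^n$ be bounded, convex and open, and let $\rho=\operatorname{dist}(\cdot,\partial B)$. Define $\iota f=\sqrt{2m}\,h_f$ for $f\in L^2(\R^n)$. Then
$$
\|\iota f\|^2=\frac1{(2\pi)^n}\int\frac m\omega|\hat f|^2dp .
$$
So $\iota$ is a contraction, and $\iota^*\iota\to1$ strongly as $m\to\infty$. For $a\in\R$ let $\Pi_a$ be the spectral projection of $L$ for the interval $(-\infty,ma]$.

\begin{lem}\label{Lproj}
Let $a>0$ and $f\in L^2(B)$. As $m\to\infty$:

\smallskip\noindent
a) $\Pi_a\iota f\to0$ in norm if $f$ vanishes outside $\{\rho>a\}$;

\smallskip\noindent
b) $(1-\Pi_a)\iota f\to0$ in norm if $f$ vanishes outside $\{\rho<a\}$.
\end{lem}

\begin{proof}
All operators involved are contractions. We may thus assume that $f$ is real and smooth, with compact support in the indicated open subset of $B$.

a) Choose $d>a$ with $\rho>d$ on the support of $f$, and $\eps$ with $(1-\eps)d>a$. With $\Gamma$ from Lemma \ref{Lfilter}, define data $(g_1,f_1)$ by
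$$
\hat g_1=i\,\frac{\Gamma(\omega)-\Gamma(-\omega)}{4\omega}\,\hat f,\qquad
\hat f_1=\frac{\Gamma(\omega)+\Gamma(-\omega)}4\,\hat f .
$$
Both multipliers are even entire functions of $\omega$, hence entire functions of $p\in\C^n$. They are bounded by $C_me^{d|\Im p|}$, because $|\Im\sqrt{p\cdot p+m^2}|\le|\Im p|$. By the Paley--Wiener theorem, $g_1$ and $f_1$ are smooth and supported within distance $d$ of the support of $f$. So they belong to $C_c^\infty(B)$.

Put $h'=\sqrt{2m}\,h_+[g_1,f_1]$. We have $h_\pm[g_1,f_1]=\frac i2\Gamma(\pm\omega)\hat f$, and $\Delta\ge e^{-2\pi ma}$ on the range of $\Pi_a$. By \eqref{form},
$$
\|\Pi_ah'\|\le e^{\pi ma}\|\Delta^{1/2}h'\|\le\tfrac32\,e^{\pi m(a-(1-\eps)d)}\|f\|\longrightarrow0 .
$$
By dominated convergence,
$$
\lim_{m\to\infty}\|h'-\iota f\|^2=\frac1{(2\pi)^n}\int\big(1-\cos(\eps d|p|)\big)^2|\hat f|^2dp .
$$
The right hand side tends to zero with $\eps$, which proves a).

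b) By convexity, for each $x\in B$ there is a half-space $W=\{\ell>0\}\supset B$ with $\ell(x)=\rho(x)$. Using a partition of unity, we may assume that $0<\ell\le a_1<a$ on the support of $f$ for one such half-space. Write $\omega(D)=(m^2-\nabla^2)^{1/2}$. By \eqref{BW},
\begin{equation}\label{moments}
(L_W/m)^k\iota f=\iota\,\big(m^{-1}\omega(D)\,\ell\big)^kf .
\end{equation}
The operators $m^{-1}\omega(D)$ converge to the identity on the Schwartz space. So the norm of \eqref{moments} is bounded for $m\ge1$ and tends to $\|\ell^kf\|\le a_1^k\|f\|$.

Fix $a_2\in(a_1,a)$. By Chebyshev's inequality, the spectral measure $\mu_W$ for $\iota f$ satisfies
$$
\limsup_{m\to\infty}\mu_W\big((ma_2,\infty)\big)\le(a_1/a_2)^{2k}\|f\|^2
$$
for every $k$. This limit is therefore zero. Now apply \eqref{tail} with the levels $ma_2$ and $ma$.
\end{proof}

\subsection{Passage to the limit}
Regard $\iota$ as an operator on $L^2(B)$. For all but countably many $a>0$ the set $\{\rho=a\}$ is null. For such $a$, Lemma \ref{Lproj} gives
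$$
\iota^*(1-\Pi_a)\iota f\longrightarrow\mathbf 1_{\{\rho>a\}}f\qquad\text{in }L^2(B).
$$

Let $f\in C_c^\infty(B)$ be real. By \eqref{defM} and the spectral theorem,
$$
\frac{Mf}{2\pi}=\iota^*\frac Lm\,\iota f
=\int_0^\infty\iota^*(1-\Pi_a)\iota f\,da-\int_0^\infty\iota^*\Pi_{-a}\iota f\,da .
$$
By \eqref{kms}, $\|\Pi_{-a}\iota f\|\le e^{-\pi ma}\|f\|$, so the second integral tends to zero. Use \eqref{tail} with the levels $ma/2$ and $ma$, and \eqref{moments} with $k=2$. This gives $\|(1-\Pi_a)\iota f\|\le C_f(1+a)^{-2}$ for all $m\ge1$. By dominated convergence the first integral tends to
$$
\int_0^\infty\mathbf 1_{\{\rho>a\}}f\,da=\rho f .
$$
Lemma \ref{Lcomp} bounds $\|M\|$ independently of $m$. The convergence therefore extends to all $f\in L^2(B)$. \qed

\section{Applications: the proofs}

\subsection{Proof of Proposition \ref{P1}}
The map $f\mapsto f(|x|)/(\sqrt{2\pi}\,|x|)$ is unitary from the odd functions in $L^2(\R)$ onto the radial functions in $L^2(\R^3)$. It intertwines the Laplacians, and hence the operators $\omega(D)$. It maps the odd elements of $C_c^\infty(-1,1)$ onto the radial elements of $C_c^\infty(B)$.

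Rotations commute with $\Delta$. Averaging over them shows that smooth radial data form a core for the radial part of \eqref{form}. The same holds for odd data on the interval. So the two parts of $\Delta$ are unitarily equivalent, and so are the corresponding parts of $M$.

If $M$ were a multiplication operator, its multiplier would be radial. The odd part of $M$ on the interval would then be a multiplication operator, contrary to part 4 of Theorem \ref{T1}. If $M$ were independent of $m$, it would equal multiplication by $2\pi(1-|x|)$, by Theorem \ref{T2}. This has just been excluded. \qed

\subsection{Proof of Proposition \ref{P2}}
Center the ball at the origin. The supremum equals $\|M\|$. Lemma \ref{Lcomp} gives $0\le M\le2\pi(R\pm x_1)$, and averaging the two upper bounds yields $\|M\|\le2\pi R$. By Theorem \ref{T2}, $M$ converges strongly to multiplication by $2\pi(R-|x|)$, which has norm $2\pi R$. The norm is lower semicontinuous under strong convergence, and the claim follows. \qed

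\begin{thebibliography}{99}

\bibitem{ABCH} R. Arias, D. Blanco, H. Casini, M. Huerta, Local temperatures and local terms in modular Hamiltonians, \emph{Phys. Rev. D} 95 (2017), 065005.

\bibitem{ACHP} R. Arias, H. Casini, M. Huerta, D. Pontello, Entropy and modular Hamiltonian for a free chiral scalar in two intervals, \emph{Phys. Rev. D} 98 (2018), 125008.

\bibitem{BW} J. Bisognano, E. Wichmann, On the duality condition for a Hermitian scalar field, \emph{J. Math. Phys.} 16 (1975), 985--1007.

\bibitem{BCM} H. Bostelmann, D. Cadamuro, C. Minz, On the mass dependence of the modular operator for a double cone, \emph{Ann. Henri Poincar\'e} 24 (2023), 3031--3054.

\bibitem{BGL} R. Brunetti, D. Guido, R. Longo, Modular localization and Wigner particles, \emph{Rev. Math. Phys.} 14 (2002), 759--785.

\bibitem{CFM} D. Cadamuro, M. B. Fr\"ob, C. Minz, Modular Hamiltonian for fermions of small mass, \emph{Ann. Henri Poincar\'e} (2025).

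\bibitem{CH} H. Casini, M. Huerta, Entanglement and alpha entropies for a massive scalar field in two dimensions, \emph{J. Stat. Mech.} (2005), P12012.

\bibitem{CK} P. Chigansky, M. Kleptsyna, Exact asymptotics in eigenproblems for fractional Brownian covariance operators, \emph{Stochastic Process. Appl.} 128 (2018), 2007--2059.

\bibitem{CLR} F. Ciolli, R. Longo, G. Ruzzi, The information in a wave, \emph{Comm. Math. Phys.} 379 (2020), 979--1000.

\bibitem{EDTP} V. Eisler, G. Di Giulio, E. Tonni, I. Peschel, Entanglement Hamiltonians for non-critical quantum chains, \emph{J. Stat. Mech.} (2020), 103102.

\bibitem{FG} F. Figliolini, D. Guido, The Tomita operator for the free scalar field, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 51 (1989), 419--435.

\bibitem{Gakhov} F. D. Gakhov, \emph{Boundary Value Problems}, Dover, 1990.

\bibitem{HL} P. Hislop, R. Longo, Modular structure of the local algebras associated with the free massless scalar field theory, \emph{Comm. Math. Phys.} 84 (1982), 71--85.

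\bibitem{LM} R. Longo, G. Morsella, The massless modular Hamiltonian, \emph{Comm. Math. Phys.} 400 (2023), 1181--1201.

\bibitem{SMJ} M. Sato, T. Miwa, M. Jimbo, Holonomic quantum fields III, IV, \emph{Publ. Res. Inst. Math. Sci.} 15 (1979).

\bibitem{SW} B. Schroer, H.-W. Wiesbrock, Modular theory and geometry, \emph{Rev. Math. Phys.} 12 (2000), 139--158.

\bibitem{TW} C. Tracy, H. Widom, Fredholm determinants and the mKdV/sinh-Gordon hierarchies, \emph{Comm. Math. Phys.} 179 (1996), 1--9.

\bibitem{Ukai} S. Ukai, Asymptotic distribution of eigenvalues of the kernel in the Kirkwood--Riseman integral equation, \emph{J. Math. Phys.} 12 (1971), 83--92.

\end{thebibliography}

\end{document}
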